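\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Cl}{\mathrm{Cl}}

\begin{document}

\begin{center}
{\large Infinite $p$-class field towers in every degree at least four}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract.}
We prove that for every prime $p$ and every $d\geq 4$ there are infinitely
many number fields of degree $d$ with an infinite Hilbert $p$-class field
tower. When $d\geq 6p^{2}$ the signature can be prescribed as well, so for
each $p$ such fields exist in all but finitely many signatures. Both
statements come from new lower bounds for the $n$-rank of a class group.
For instance, for every $n$ there are infinitely many quartic fields whose
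class group contains $(\Z/n\Z)^{5}$, and infinitely many fields of degree 12
whose class group contains $(\Z/n\Z)^{17}$. Nakano's theorem gives the
exponents 3 and 7.

\section{Introduction}

By the theorem of Golod and Shafarevich \cite{GS}, a number field has an
infinite $p$-class field tower once the $p$-rank of its class group is large
compared with its unit rank. Genus theory supplies such fields in every
degree divisible by $p$. For a degree $d>1$ prime to $p$, and especially for
$p>d$, their existence is a much harder problem. It would follow from the
conjecture that the $p$-rank of the class group is unbounded in each degree
$d>1$. In this paper we solve the problem for all $p$ and all $d\geq 4$,
without that conjecture. Our results do not cover the degrees 2 and 3.

Let $K$ be a number field of degree $d$, with $r_{1}$ real and $r_{2}$
complex places. For $n\geq 2$, the $n$-rank of the class group $\Cl(K)$ is
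the largest $r$ such that $\Cl(K)$ contains $(\Z/n\Z)^{r}$. For every $n$ we
will construct infinitely many fields of each of the following kinds.
\[
\begin{array}{lll}
\mbox{degree} & \mbox{signature} & n\mbox{-rank at least}\\ \hline
2\leq d\leq 10 \mbox{ or } d=12\quad & r_{1}\leq 1, \mbox{ and also } r_{1}=d\quad & r_{2}+d-1\\
d\geq 4 & r_{1}\leq 1, \mbox{ and also } r_{1}=d & r_{2}+3\\
d\geq \max(2,(n-1)^{2}) & \mbox{any} & r_{2}+d/(n-1)-n
\end{array}
\]
The first two lines give infinite $p$-class field towers in every degree
$d\geq 4$. The third gives them in every signature of degree $d\geq 6p^{2}$,
including the totally real one.

Here is what was known to us for general $n$. Yamamoto \cite{Ya} obtained
$n$-rank 2 for imaginary and $n$-rank 1 for real quadratic fields. This is
the case $d=2$ of the first line. Azuhata and Ichimura \cite{AI} obtained
$n$-rank $r_{2}$, and Nakano \cite{Na} obtained $r_{2}+1$ in every signature.
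Nakano \cite{Na2} also obtained $n$-rank 2 for cyclic cubic fields. Levin
\cite{Le} reached about $d/2+d/(n-1)-n$ for $d>(n-1)^{2}$, using fields with
very few real places.

For odd $p$, Nakano's bound is enough for an infinite tower when $d=12$ or
$d\geq 14$. For $p=3$ and $p=5$ the even degrees are covered by the quadratic
fields of Craig \cite{Cr} and Mestre \cite{Me2}, together with the criterion
of Koch and Venkov \cite{KV}. For general $p$ these results leave open the
degrees $4,5,\ldots,11$ and 13. In large degree they leave open the
signatures with few complex places.

We use the geometric method of Levin \cite{Le} and of Gillibert and Levin
\cite{GL}; see also Kulkarni and Levin \cite{KL}. Torsion in the Jacobian of
a curve is specialized to ideal classes by Hilbert's irreducibility theorem.
Theorem~\ref{global} below is a version of their method, and we prove it in
full. There are two new ingredients. The first is the use of the curves
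$y^{N}=A(x)/B(x)$ with $A-B$ constant. For these curves, the factors of both
$A$ and $B$ contribute ideal classes and nothing is lost at the bad primes.
Solutions of the Prouhet--Tarry--Escott problem then give the first line of
the table. The second is a construction at the real place which realizes
every signature. We apply it to superelliptic curves of the kind used by
Levin, with the approximate roots of polynomials that appear in \cite{Me1}
and \cite{Le}.

In section~\ref{kummer} we describe two subgroups of $K^{\ast}/K^{\ast n}$,
one related to the class group and one coming from a curve. In
section~\ref{local} we compare them at the finite primes and then study the
real place. In section~\ref{glob} we assemble the local results and prove
the bounds in the table. Section~\ref{towers} contains the application to
class field towers and three examples.

\section{Kummer classes and class groups}
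\label{kummer}

Fix $n\geq 2$. For a number field $K$ with unit group $U$, let $V(K)$ be the
subgroup of $K^{\ast}/K^{\ast n}$ of classes whose valuation at every finite
prime is divisible by $n$. If $\alpha$ represents an element of $V(K)$, then
$(\alpha)=\mathfrak{a}^{n}$ for a fractional ideal $\mathfrak{a}$. Sending
$\alpha$ to the class of $\mathfrak{a}$ gives an exact sequence
\[
1\rightarrow U/U^{n}\rightarrow V(K)\rightarrow \Cl(K)[n]\rightarrow 1.
\]

\begin{lemma}
\label{units}
Let $W\subseteq V(K)$ be isomorphic to $(\Z/n\Z)^{w}$. Assume that no
non-trivial element of $W$ is represented by a root of unity. Then the
$n$-rank of $\Cl(K)$ is at least $w-(r_{1}+r_{2}-1)$.
\end{lemma}
\begin{proof}
Let $u=r_{1}+r_{2}-1$, and assume $w>u$, as we may. Let $\mu$ be the torsion
subgroup of $U$. By assumption, the kernel of $W\rightarrow\Cl(K)$ injects
into $U/\mu U^{n}\cong(\Z/n\Z)^{u}$. So it is generated by $u$ elements. By
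the theory of elementary divisors, the quotient of $W$ by this kernel has
$(\Z/n\Z)^{w-u}$ as a direct summand.
\end{proof}

Our groups $W$ will come from the following data. Let $F_{1},\ldots,F_{m}$
be distinct monic irreducible polynomials in $\Q[x]$, with $m\geq 2$ and
$F_{1}$ linear. Let $e_{1},\ldots,e_{m}$ be non-zero integers with $e_{2}=1$.
Let $N$ be a positive integer divisible by every $ne_{j}$. Define
$L=\Q(x,y)$ by
\begin{equation}
\label{curve}
y^{N}=\Phi(x),\qquad \Phi=F_{1}^{e_{1}}\cdots F_{m}^{e_{m}}.
\end{equation}
Since $\Phi$ has a simple zero, $L\overline{\Q}$ has degree $N$ over
$\overline{\Q}(x)$. Thus $L$ is the function field of a geometrically
irreducible curve. Put
\[
\gamma_{j}=F_{j}/F_{1}^{\deg F_{j}}\qquad (3\leq j\leq m).
\]

\begin{lemma}
\label{indep}
If $\prod\gamma_{j}^{b_{j}}$ is an $n$th power in $L\overline{\Q}$, then $n$
divides every $b_{j}$.
\end{lemma}
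\begin{proof}
The element $\prod\gamma_{j}^{b_{j}N/n}$ of $\overline{\Q}(x)$ is an $N$th
power in $L\overline{\Q}$. By Kummer theory it equals $\Phi^{a}$ times an
$N$th power in $\overline{\Q}(x)$, for some integer $a$. Comparing orders at
a root of $F_{2}$ shows that $N$ divides $a$. Comparing orders at a root of
$F_{j}$ then shows that $N$ divides $b_{j}N/n$.
\end{proof}

Call an element $t\in L$ a {\em parameter} if $L=\Q(x,t)$ and $t$ is integral
over $\Q[x]$. Let $P(X,T)$ be the irreducible polynomial with $P(x,t)=0$.
Its degree in $X$ is $d=[L:\Q(t)]$, which we call the degree of $t$. Our
fields will be generated by a root $\theta$ of $P(X,\tau)$ with $\tau\in\Q$,
and $W$ will be generated by the $\gamma_{j}(\theta)$.

\section{Local computations}
\label{local}

We begin with the finite primes, where we must decide whether the
$\gamma_{j}(\theta)$ satisfy the conditions defining $V(K)$. Let $S$ be a
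finite set of rational primes outside of which the $F_{j}$ have integral
coefficients and their pairwise resultants are units.

\begin{lemma}
\label{finite}
Let $t$ be a parameter. There are real numbers $M_{\ell}$, for $\ell\in S$,
with the following property. Let $(\theta,\eta)$ be a solution of
{\rm (\ref{curve})} in a number field $K$ with all $F_{j}(\theta)\neq 0$.
Assume that the value $\tau$ of $t$ at this point is rational and that
$|\tau|_{\ell}>M_{\ell}$ for all $\ell\in S$. Then every $\gamma_{j}(\theta)$
represents an element of $V(K)$.
\end{lemma}
\begin{proof}
Let $v$ be the normalized valuation at a prime of $K$ over $\ell$.

Suppose that $\ell\notin S$. If $v(\theta)<0$, then
$v(F_{j}(\theta))=v(\theta)\deg F_{j}$ for all $j$, so
$v(\gamma_{j}(\theta))=0$. If $v(\theta)\geq 0$, then all
$v(F_{j}(\theta))$ are non-negative. At most one is positive, since the
resultants are units. For that index we have
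$e_{j}v(F_{j}(\theta))=Nv(\eta)$. So every $v(F_{j}(\theta))$ is divisible
by $n$.

Suppose that $\ell\in S$. Let $\rho$ be an upper bound for the $\ell$-adic
absolute values of the roots of the $F_{j}$. The function $t$ satisfies a
monic equation with coefficients in $\Q[x]$, and these coefficients are
bounded on the disc $|x|\leq\rho$ in $\overline{\Q}_{\ell}$. So there is an
$M_{\ell}$, independent of $K$, such that $|\theta|\leq\rho$ implies
$|\tau|\leq M_{\ell}$. If $|\tau|>M_{\ell}$, we therefore have
$|\theta|>\rho$. Then $|F_{j}(\theta)|=|\theta|^{\deg F_{j}}$ for all $j$,
and again $v(\gamma_{j}(\theta))=0$.
\end{proof}

We turn to the real place. For the rest of this section all polynomials have
real coefficients. Say that a polynomial has {\em type $\nu$} if it has
exactly $\nu$ real roots and they are all simple. A {\em block of size $k$}
is a pair $(g,f)$ such that $g$ is monic of degree $k$, the degree of $f$ is
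$(n-1)k$, and $g^{n}-f$ has $nk$ distinct real roots. The type and the
leading coefficient of the block are those of $f$.

\begin{lemma}
\label{blocks}
Let $\lambda$ be a non-zero real number.
\begin{enumerate}
\item If $0\leq\nu\leq n-1$ and $\nu\equiv n-1\pmod 2$, there is a block of
size 1, type $\nu$ and leading coefficient $\lambda$.
\item If $n$ is even and $\lambda>0$, there is a block of size 2, type 0 and
leading coefficient $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a monic polynomial $H(w)$ of degree $n$ with $n$ distinct real roots.
Its critical points $\xi$ are real and simple. The critical values of
$H(w)+\epsilon w$ are $H(\xi)+\epsilon\xi+O(\epsilon^{2})$. So after a small
perturbation we may assume that the critical values of $H$ are distinct. The
local maxima of $H$ are positive and its local minima are negative. As $u$
increases from 0 through non-critical values, the number of real roots of
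$H-u$ starts at $n$. It drops by two at each local maximum and ends at 1 or
2. So there is a $u>0$ for which $H-u$ has type $\nu+1$. Translate $w$ so
that $H(0)=u$; then $H'(0)\neq 0$. Put
\[
f(z)=z^{n}\bigl(1-H(1/z)/u\bigr).
\]
This polynomial has degree $n-1$. Its roots are the reciprocals of the
non-zero roots of $H-u$, so it has type $\nu$. The roots
$b_{1},\ldots,b_{n}$ of $z^{n}-f(z)$ are the reciprocals of the roots of $H$,
so they are real, distinct and non-zero. Thus $(z,f)$ is a block. Replacing
$f(z)$ by $c^{n}f(z/c)$, for a real $c\neq 0$, preserves these properties and
multiplies the leading coefficient by $c$. This proves the first statement.

For the second, take the block just constructed with $\nu=1$ and leading
coefficient $\lambda$. Let $w_{0}$ be the real root of $f$. We have
$f(b_{i})=b_{i}^{n}>0$, so $b_{i}>w_{0}$ for all $i$. Choose $w_{1}$ with
$w_{0}<w_{1}<\min b_{i}$. Then $(z^{2}+w_{1},f(z^{2}+w_{1}))$ is the required
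block.
\end{proof}

\begin{prop}
\label{real}
Let $d=(n-1)k+e$ with $0\leq e<k$. Let $0\leq r_{1}\leq d$ with
$r_{1}\equiv d\pmod 2$. There are monic polynomials $G,A\in\Q[x]$, of degrees
$k$ and $nk$, such that $A$ has $nk$ distinct rational roots and
$(G+\tau)^{n}-A$ has degree $d$ and type $r_{1}$ for all real $\tau$ near 0.
\end{prop}
\begin{proof}
We first reduce to a problem over $\R$. For $A$ monic of degree $nk$, let
$R_{A}$ be the monic polynomial of degree $k$ with $A^{1/n}=R_{A}+O(1/x)$ as
a Laurent series in $1/x$. Its coefficients are polynomials over $\Q$ in
those of $A$, and $R_{A}^{n}-A$ has degree less than $(n-1)k$. If $w\neq 0$
has degree less than $k$, then $(R_{A}+w)^{n}-R_{A}^{n}$ has degree
$(n-1)k+\deg w$. So for a monic $G$ of degree $k$, the polynomial $G^{n}-A$
has degree $d$ exactly when $w=G-R_{A}$ has degree $e$.

Among polynomials of degree $d$, having type $r_{1}$ is an open condition.
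So it is enough to find real $G$ and $A$ such that $A$ has $nk$ distinct real
roots and $G^{n}-A$ has degree $d$ and type $r_{1}$. We can then move the
roots of $A$ and the $e+1$ coefficients of $w$ to nearby rational numbers.
Adding a small $\tau$ is a further small change of $w$.

Write $k=k_{1}+\cdots+k_{J}$ with $1\leq k_{1}\leq\cdots\leq k_{J}\leq 2$,
where all $k_{j}=1$ if $n$ is odd. Let $h$ be monic of degree $e$ and type
$\nu_{0}$, with all of its real roots negative. For $1\leq j\leq J$ put
\[
D_{j}=\prod_{i\neq j}(j-i)^{k_{i}},\qquad \lambda_{j}=h(j)/D_{j}.
\]
If $k_{j}=2$, then $k_{i}=2$ for all $i>j$, and so $\lambda_{j}>0$. By
lemma~\ref{blocks} we can choose a block $(g_{j},\lambda_{j}q_{j})$ of size
$k_{j}$ with $q_{j}$ monic. Let $\nu_{j}$ be its type. For $\epsilon>0$ let
$\epsilon_{j}=\epsilon^{1/k_{j}}$ and define
\[
G=\prod_{j}\epsilon\, g_{j}\Bigl(\frac{x-j}{\epsilon_{j}}\Bigr),\qquad
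f=\epsilon\, h(x)\prod_{j}\epsilon^{n-1}q_{j}\Bigl(\frac{x-j}{\epsilon_{j}}\Bigr),
\qquad A=G^{n}-f.
\]
The $j$th factors of the two products are monic. They tend to $(x-j)^{k_{j}}$
and $(x-j)^{(n-1)k_{j}}$ as $\epsilon\rightarrow 0$. Thus $G$ is monic of
degree $k$, the degree of $f$ is $d<nk$, and $A$ is monic of degree $nk$.
For each $j$ and each real $z$ we have
\[
\lim_{\epsilon\rightarrow 0}\epsilon^{-n}A(j+\epsilon_{j}z)
=D_{j}^{n}g_{j}(z)^{n}-h(j)D_{j}^{n-1}q_{j}(z)
=D_{j}^{n}\bigl(g_{j}(z)^{n}-\lambda_{j}q_{j}(z)\bigr).
\]
The limit changes sign $nk_{j}$ times. So for small $\epsilon$ the polynomial
$A$ has $nk_{j}$ distinct real roots near $j$, and hence $nk$ in all. Also,
for small $\epsilon$, the polynomial $f$ has type
$\nu_{0}+\nu_{1}+\cdots+\nu_{J}$.

Let us see which types arise. Let $\bar e,\bar k\in\{0,1\}$ be the residues
of $e,k$ modulo 2. We may take for $\nu_{0}$ any of
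$\bar e,\bar e+2,\ldots,e$. If $n$ is odd, each $\nu_{j}$ with $j\geq 1$ may
be any of $0,2,\ldots,n-1$, so every $r_{1}$ arises. If $n$ is even, blocks
of size 1 give every $r_{1}\geq k+\bar e$. Using $b$ blocks of size 2, and
blocks of size 1 and type 1 otherwise, gives $r_{1}=k-2b+\bar e$. So we reach
every $r_{1}\geq\bar k+\bar e$.

The only case left is that $n$ is even, $k$ and $e$ are odd, and $r_{1}=0$.
Take any monic $A$ with $nk$ distinct real roots. Choose $\beta\in\R$ with
$A(\beta)<0$, and let $G=R_{A}+c(x-\beta)^{e}$ with $c\geq 1$. There is an
$X$, independent of $c$, such that for $|x|\geq X$ the numbers $R_{A}(x)$ and
$(x-\beta)^{e}$ have the same sign and
\[
|G(x)|\geq |R_{A}(x)|+1>|A(x)|^{1/n}.
\]
The compact set where $|x|\leq X$ and $A(x)\geq 0$ does not contain $\beta$.
So $G^{n}>A$ on this set when $c$ is large. Where $A(x)<0$ the same
inequality is trivial. Thus $G^{n}-A$ has degree $d$ and no real root.
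\end{proof}

\section{Global computations}
\label{glob}

We use Hilbert's irreducibility theorem in the following form
\cite[chapter 9]{Se}. Let $E$ be a number field and $L'$ a finite extension
of $E(t)$. Call $\tau\in\Q$ {\em inert} if the place $t=\tau$ has a single
extension to $L'$, of residue degree $[L':E(t)]$. Then only $O(H)$ rational
numbers of height at most $H$ fail to be inert.

\begin{thm}
\label{global}
Let $L$ be given by {\rm (\ref{curve})} and let $t$ be a parameter of degree
$d=r_{1}+2r_{2}\geq 2$. Assume that $P(X,\tau)$ has exactly $r_{1}$ real
roots for all $\tau$ in a non-empty open interval $I$. Then there are
infinitely many number fields of signature $(r_{1},r_{2})$, with no roots of
unity other than $\pm 1$, whose class group has $n$-rank at least
\[
r_{2}+m-d-1.
\]
\end{thm}
\begin{proof}
Let $E$ be a finite Galois extension of $\Q$ containing the $2n$th roots of
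unity and all roots of unity of degree at most $d$. Let
\[
L'=EL(\gamma_{3}^{1/n},\ldots,\gamma_{m}^{1/n}).
\]
The curve is geometrically irreducible, so $[EL:E(t)]=d$. By
lemma~\ref{indep} and Kummer theory, $[L':EL]=n^{m-2}$. So the monomials
$x^{a}\prod\gamma_{j}^{b_{j}/n}$, with $0\leq a<d$ and $0\leq b_{j}<n$, are a
basis of $L'$ over $E(t)$. For all but finitely many $\tau$, they are an
integral basis at $t=\tau$, the polynomial $P(X,\tau)$ has degree $d$, and
the $F_{j}(x)$ have neither zeros nor poles over $t=\tau$. We discard the
other values of $\tau$.

The conditions $\tau\in I$ and $|\tau|_{\ell}>M_{\ell}$ for $\ell\in S$ are
non-empty open conditions at finitely many places. The number of rationals of
height at most $H$ that satisfy them grows like a positive multiple of
$H^{2}$. So we can choose such a $\tau$ that is inert. Let $\theta$ be a root
of $P(X,\tau)$ and let $K=\Q(\theta)$. This is the residue field of $L$ over
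$t=\tau$, so it contains the value $\eta$ of $y$. We have
\[
[KE:E]=d,\qquad
[KE(\gamma_{3}(\theta)^{1/n},\ldots,\gamma_{m}(\theta)^{1/n}):KE]=n^{m-2}.
\]

The first equality shows that $K$ has degree $d$ and signature
$(r_{1},r_{2})$, and that $K\cap E=\Q$. In particular its only roots of unity
are $\pm 1$. Let $W$ be the subgroup of $K^{\ast}/K^{\ast n}$ generated by
the $\gamma_{j}(\theta)$. The second equality shows that
$W\cong(\Z/n\Z)^{m-2}$ and that $W$ injects into
$(KE)^{\ast}/(KE)^{\ast n}$. Since $-1$ is an $n$th power in $E$, it does not
represent a non-trivial element of $W$. By lemma~\ref{finite} we have
$W\subseteq V(K)$. By lemma~\ref{units} the $n$-rank of $\Cl(K)$ is at least
\[
m-2-(r_{1}+r_{2}-1)=r_{2}+m-d-1.
\]

Given finitely many such fields, we can enlarge $E$ so that it contains them.
Since $K\cap E=\Q$, the construction then gives a new one.
\end{proof}

Our first application is uniform in $n$.

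\begin{prop}
\label{constant}
Let $A\in\Q[x]$ be monic of degree $d\geq 2$ with $d$ distinct rational
roots. Let $c\in\Q^{\ast}$, and suppose that $B=A-c$ has $b$ distinct monic
irreducible factors. Let $r_{2}$ be either 0 or $\lfloor d/2\rfloor$. For
every $n\geq 2$ there are infinitely many fields of degree $d$ with $r_{2}$
complex places, and no roots of unity other than $\pm 1$, whose class group
has $n$-rank at least $r_{2}+b-1$.
\end{prop}
\begin{proof}
Take $\Phi=A/B$ and $N=n\cdot d!$, and let $F_{1}$ and $F_{2}$ be factors of
$A$. Since $A$ and $B$ are coprime, $m=d+b$. Let $t=1/(y-1)$, so that
$L=\Q(x,t)$. From $y^{N}-1=c/B$ we get
\[
t=c^{-1}(B+By+\cdots+By^{N-1}).
\]
Each term is integral over $\Q[x]$, because $(By^{i})^{N}=A^{i}B^{N-i}$. So
$t$ is a parameter. The polynomial $A(X)-Y^{N}B(X)$ is irreducible and
$\Q(t)=\Q(y)$, so $t$ has degree $d$.

For $\tau\neq 0$ put $s=1+1/\tau$. The roots of $P(X,\tau)$ are those of
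$A-s^{N}B$. If $s$ is near 0, they are all real. If $s\neq 1$ is near 1, they
are the solutions of $B(X)=c/(s^{N}-1)$. The right side tends to $-\infty$ as
$s$ tends to 1 from the appropriate side. There is then one real root if $d$
is odd, and none if $d$ is even. Now apply theorem~\ref{global}.
\end{proof}

\begin{thm}
\label{uniform}
Let $n,d\geq 2$ and let $r_{2}$ be either 0 or $\lfloor d/2\rfloor$. There
are infinitely many fields of degree $d$ with $r_{2}$ complex places, and no
roots of unity other than $\pm 1$, whose class group has $n$-rank at least
\begin{enumerate}
\item $r_{2}+d-1$, if $d\leq 10$ or $d=12$;
\item $r_{2}+3$, if $d\geq 4$.
\end{enumerate}
\end{thm}
\begin{proof}
By Newton's identities, two monic polynomials of degree $d$ differ by a
constant exactly when their roots have the same $j$th power sums for
$1\leq j\leq d-1$. Two different sets of integers with this property form an
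ideal solution of the Prouhet--Tarry--Escott problem. The following solutions
are known; see \cite{BLP} for their history. The one of size 10 was found in
that paper, and the one of size 12 is due to Kuosa, Meyrignac and Chen.
\[
\begin{array}{r|l|l}
d & \mbox{roots of } A & \mbox{roots of } B\\ \hline
2 & \pm\{1\} & \pm\{2\}\\
3 & -2,-1,3 & \mbox{their negatives}\\
4 & \pm\{1,8\} & \pm\{4,7\}\\
5 & -8,-7,1,5,9 & \mbox{their negatives}\\
6 & \pm\{4,9,13\} & \pm\{1,11,12\}\\
7 & -51,-33,-24,7,13,38,50 & \mbox{their negatives}\\
8 & \pm\{2,16,21,25\} & \pm\{5,14,23,24\}\\
9 & -98,-82,-58,-34,13,16,69,75,99 & \mbox{their negatives}\\
10 & \pm\{99,100,188,301,313\} & \pm\{71,131,180,307,308\}\\
12 & \pm\{22,61,86,127,140,151\} & \pm\{35,47,94,121,146,148\}
\end{array}
\]
The first statement follows from proposition~\ref{constant} with $b=d$.

For the second statement we may now assume that $d\geq 11$. We have
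\begin{align*}
(x-\alpha)(x-\beta)(x+\alpha+\beta)&=x^{3}-x+\alpha\beta(\alpha+\beta)
&&\mbox{if } \alpha^{2}+\alpha\beta+\beta^{2}=1,\\
(x^{2}-\alpha^{2})(x^{2}-\beta^{2})&=x^{4}-x^{2}+\alpha^{2}\beta^{2}
&&\mbox{if } \alpha^{2}+\beta^{2}=1.
\end{align*}
Both conics have infinitely many rational points. So there are infinitely
many polynomials of each of the forms $x^{3}-x+\lambda$ and
$x^{4}-x^{2}+\lambda$ that split into distinct linear factors over $\Q$. A
given number is a root of at most one polynomial of each form. Write $d$ as a
sum of 3's and 4's. We can then choose a product $A$ of such polynomials
having $d$ distinct non-zero rational roots.

Each factor is congruent to a constant modulo $x^{3}-x$. Hence $B=A-A(0)$ is
divisible by $x(x-1)(x+1)$. By Rolle's theorem $B'=A'$ has simple roots, so
the roots of $B$ have multiplicity at most 2. As $d>6$, the polynomial $B$
has a fourth irreducible factor. So proposition~\ref{constant} applies with
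$b\geq 4$.
\end{proof}

The second application allows any signature.

\begin{thm}
\label{signature}
Let $n,d\geq 2$ with $d\geq(n-1)^{2}$. Write $d=(n-1)k+e$ with
$0\leq e\leq n-2$. In every signature $(r_{1},r_{2})$ of degree $d$ there are
infinitely many fields whose class group has $n$-rank at least
$r_{2}+k-e-1$. This number is greater than $r_{2}+d/(n-1)-n$.
\end{thm}
\begin{proof}
We have $k\geq n-1>e$. Take $G$ and $A$ from proposition~\ref{real}. Let
$\Phi=A$ and $N=n$, so that $m=nk$. Then $t=y-G(x)$ is a parameter, and
\[
P(X,T)=(G(X)+T)^{n}-A(X).
\]
For all $\tau$ near 0, the polynomial $P(X,\tau)$ has degree $d$ and exactly
$r_{1}$ real roots. In particular $t$ has degree $d$. Theorem~\ref{global}
gives $n$-rank at least $r_{2}+nk-d-1=r_{2}+k-e-1$. Finally,
\[
k-e-1=\frac{d}{n-1}-\frac{en}{n-1}-1>\frac{d}{n-1}-n,
\]
because $en\leq n(n-2)<(n-1)^{2}$.
\end{proof}

\section{Class field towers}
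\label{towers}

\subsection{The existence of infinite towers}

Let $p$ be a prime and let $\rho$ be the $p$-rank of $\Cl(K)$. Let $\delta=1$
if $K$ contains a primitive $p$th root of unity, and $\delta=0$ otherwise. We
use the Golod--Shafarevich criterion in its standard refined form
\cite{GS,Ro}. It says that the $p$-class field tower of $K$ is infinite if
\begin{equation}
\label{gs}
\rho\geq 2+2\sqrt{r_{1}+r_{2}+\delta}.
\end{equation}

\begin{thm}
\label{main}
Let $p$ be a prime.
\begin{enumerate}
\item For every $d\geq 4$ there are infinitely many number fields of degree
$d$ with an infinite $p$-class field tower.
\item If $d\geq 6p^{2}$, there are infinitely many such fields in every
signature of degree $d$.
\end{enumerate}
\end{thm}
\begin{proof}
For the first statement, apply theorem~\ref{uniform} with $n=p$ and
$r_{2}=\lfloor d/2\rfloor$. We have $r_{1}+r_{2}+\delta\leq r_{2}+2$.

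If $d\geq 11$, then $\rho-2\geq r_{2}+1$ and $r_{2}\geq 5$. So
$(\rho-2)^{2}\geq 4(r_{2}+2)$, and (\ref{gs}) holds. If $5\leq d\leq 10$,
then $\rho-2\geq r_{2}+d-3\geq r_{2}+2\geq 4$. So again
$(\rho-2)^{2}\geq 4(r_{2}+2)$. If $d=4$ and $p$ is odd, then $\delta=0$ and
$\rho\geq 5>2+2\sqrt{2}$, which is (\ref{gs}).

The case $d=4$, $p=2$ is classical. An imaginary quadratic field with six
ramified finite primes has 2-rank 5, so it satisfies (\ref{gs}). Let $K$ be
any of its quadratic extensions. The compositum of its 2-class field tower
with $K$ is an infinite unramified pro-2 extension of $K$.

For the second statement, theorem~\ref{signature} with $n=p$ gives fields of
the required signature with $\rho>d/(p-1)-p$. The function
$d/(p-1)-2\sqrt{d}$ is increasing for $d\geq(p-1)^{2}$. At $d=6p^{2}$ it
exceeds $6(p+1)-5p=p+6$. Hence
\[
\rho>2\sqrt{d}+6>2+2\sqrt{d+1}.
\]
Since $r_{1}+r_{2}+\delta\leq d+1$, the criterion (\ref{gs}) holds.
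\end{proof}

In the first statement we could have taken $n$ to be a product of several odd
primes. So for any finite set of odd primes and any $d\geq 4$, there are
infinitely many fields of degree $d$ whose $p$-class field tower is infinite
for all $p$ in the set at once.

\subsection{Examples}

\noindent
Example I: {\em Quartic fields.}

\smallskip
Let $A=(x^{2}-1)(x^{2}-64)$ and $B=(x^{2}-16)(x^{2}-49)$, so that $A-B=-720$.
All the $e_{j}$ are $\pm 1$, so we may take $N=n$. We may also take
$S=\{2,3,5,7,11\}$. The fields are generated by the roots of
\[
X^{4}-65X^{2}+784+\frac{720}{s^{n}-1}.
\]
Let $s\in\Q$ satisfy $1<s^{n}<3$ and be sufficiently close to 1 at each prime
of $S$. Apart from the exceptional values in Hilbert's theorem, the field is
a totally complex quartic field whose class group contains $(\Z/n\Z)^{5}$.
Its $p$-class field tower is infinite for every odd prime $p$ dividing $n$.

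\medskip
\noindent
Example II: {\em Fields of degree 11.}

\smallskip
Let $A$ be the monic polynomial with roots
\[
\tfrac{3}{7},\ \tfrac{5}{7},\ -\tfrac{8}{7},\ \pm\tfrac{3}{5},\
\pm\tfrac{4}{5},\ \pm\tfrac{5}{13},\ \pm\tfrac{12}{13}.
\]
It takes the same value at $-1$, 0 and 1. For every $p$,
proposition~\ref{constant} gives fields of signature $(1,5)$ and $p$-rank at
least 8. For odd $p$ the criterion (\ref{gs}) asks for 7, while Nakano's
bound gives 6.

\medskip
\noindent
Example III: {\em Arbitrary split polynomials $A$ and $B$ do not suffice.}

\smallskip
Let $A=\prod(x-a_{i})$ and $B=\prod(x-b_{i})$ have degree $d\geq 2$ and $2d$
distinct integer roots. Suppose that a prime $\ell$ divides $a_{1}-b_{1}$
exactly once and divides no other difference of two roots. Let $s\in\Q$ be an
$\ell$-adic unit for which $f=A-s^{N}B$ is irreducible of degree $d$, and let
$\theta$ be a root of $f$. Then $f(a_{1})$ has $\ell$-adic valuation 1, while
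$f(a_{2})$ is a unit. So $f(a_{1}+X)$ has an Eisenstein factor over
$\Q_{\ell}$. At the corresponding prime of $K=\Q(\theta)$, the element
$(\theta-a_{1})/(\theta-a_{2})$ has valuation 1, so it does not lie in
$V(K)$. Thus the proof of theorem~\ref{uniform} does not give the bound
$r_{2}+d-1$ in all degrees. It does give it in any degree for which there is
an ideal Prouhet--Tarry--Escott solution with distinct entries.

\end{document}
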